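\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\form[1]{\langle #1\rangle}
\newcommand\Hn{\mathbb{H}^n}
\newcommand\cH{\overline{\mathbb{H}}{}^n}
\newcommand\Z{\mathbb{Z}}
\newcommand\one{\mathbf{1}}
\newcommand\vcd{\operatorname{vcd}}
\newcommand\rH{\widetilde{H}}

\title{Reflection groups, farthest mirrors, and limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $W$ be a discrete group generated by finitely many reflections of $\Hn$. We prove that the limit set of $W$ has topological dimension less than $700$, for every $n$ and with no assumption on the covolume. This extends the non-existence theorems of Vinberg, Prokhorov and Khovanskii from lattices to all finitely generated reflection groups. A corollary is that Moussong's conjecture on the dimension of word-hyperbolic Coxeter groups, which fails for abstract groups, holds for those that act by reflections on some real hyperbolic space. For right-angled groups we obtain the optimal bound, which is $7$.
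\end{abstract}

\section{Introduction}\label{s:intro}

This paper concerns the gap between Coxeter groups that are negatively curved in the coarse sense and Coxeter groups that are generated by reflections of a hyperbolic space.

By a \emph{hyperbolic reflection group} we mean a discrete group $W$ of isometries of $\Hn$, for some $n\ge2$, generated by finitely many reflections. Its \emph{limit set} $\Lambda(W)\subseteq\partial\Hn$ is the set of accumulation points of an orbit. We write $\dim$ for topological dimension and $\vcd$ for virtual cohomological dimension.

For Coxeter groups modelled on the two-sphere the gap is absent. Let $L$ be a triangulation of $\mathbb{S}^2$. Kim and Walsh \cite{KW} showed that $L$ can be drawn with acute triangles precisely when its right-angled Coxeter group is one-ended and word-hyperbolic, and by Andreev's theorem this happens precisely when that group is a cocompact reflection group of $\mathbb{H}^3$. Both geometric models disappear in high dimensions. The sphere $\mathbb{S}^d$ has no acute triangulation for $d\ge4$ \cite{KW}, and $\Hn$ has no reflection group of finite covolume for $n\ge996$ \cite{Vin84,Pro,Kho}. On the other hand, there are word-hyperbolic Coxeter groups of every dimension \cite{JS}. One might hope to realize them as reflection groups of infinite covolume, in a hyperbolic space with many dimensions to spare. This leads to the following question.

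\begin{question}\label{que:main}
Can a hyperbolic reflection group have a limit set of arbitrarily large dimension?
\end{question}

Several nearby quantities are certainly unbounded.

\begin{example}\label{ex:unbounded}
The reflections in $n+1$ disjoint hyperplanes in general position generate a group that preserves no proper subspace of $\Hn$, so there is no bound on $n$. A Euclidean reflection group acting cocompactly on a horosphere has $\vcd$ equal to $n-1$, although its limit set is one point. Finally, take infinitely many disjoint closed round discs in $\partial\Hn$ whose union is dense. The reflections in their boundaries generate a discrete group whose limit set is the whole sphere. So finite generation is essential in Question~\ref{que:main}.
\end{example}

Our main result is that the answer is negative.

\begin{theorem}\label{th:main}
Every hyperbolic reflection group $W$ satisfies $\dim\Lambda(W)<700$.
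\end{theorem}

When $W$ has finite covolume the limit set is $\mathbb{S}^{n-1}$, and we recover the theorem of Prokhorov and Khovanskii. The proof also shows that cusps, as in Example~\ref{ex:unbounded}, are the only source of large cohomological dimension.

\begin{theorem}\label{th:vcd}
Let $W$ be a hyperbolic reflection group and let $r$ be the largest rank of a free abelian subgroup of $W$. Then $\vcd W\le\max\{700,r\}$.
\end{theorem}

Moussong conjectured that the $\vcd$ of word-hyperbolic Coxeter groups is bounded, and Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} gave right-angled counterexamples. By Theorem~\ref{th:vcd} the conjecture is true for hyperbolic reflection groups, and the counterexamples of large dimension are far from being such groups.

\begin{corollary}\label{cor:qi}
A word-hyperbolic group whose boundary has dimension at least $700$ is not quasi-isometric to any hyperbolic reflection group.
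\end{corollary}

A reflection group is \emph{right-angled} if the dihedral angles of its chamber are all $\pi/2$. For such groups we get much smaller bounds.

\begin{theorem}\label{th:right}
Let $W$ be a right-angled hyperbolic reflection group.
\begin{enumerate}[(1)]
\item We have $\dim\Lambda(W)\le7$, and this bound is attained.
\item If $W$ is word-hyperbolic, then $\dim\Lambda(W)\le4$ and $\vcd W\le5$.
\end{enumerate}
\end{theorem}

Part (2) is within one of optimal, because of the right-angled $120$-cell in $\mathbb{H}^4$. It implies that no word-hyperbolic right-angled Coxeter group with $\vcd\ge6$ is isomorphic to a hyperbolic reflection group. In Proposition~\ref{p:HS} we give an example with $\vcd$ two that is excluded for a different reason.

Agol, Long and Reid \cite{ALR} proved separability theorems for Bianchi groups by virtually embedding them in a right-angled reflection group of a larger hyperbolic space. Many arithmetic lattices, in all dimensions, virtually embed in \emph{abstract} right-angled Coxeter groups \cite{BHW}. The geometric version of this embedding has a ceiling.

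\begin{corollary}\label{cor:sub}
Suppose that a subgroup of a hyperbolic reflection group $W$ preserves a totally geodesic subspace $\mathbb{H}^m$ and acts on it with finite covolume. Then $m\le700$, and $m\le8$ if $W$ is right-angled.
\end{corollary}

The idea of the proof is as follows. Kim and Walsh obtain acute triangulations from the directions of the perpendiculars dropped from a base point to the faces of a chamber. We use the lengths of the same perpendiculars. Starting from a cohomology class of high degree, we pass to the farthest facet that carries the class, then to the farthest facet of that facet, and so on. At each step the hyperbolic sine of the distance to the base point grows by a definite factor. But the mirrors that we collect generate a finite group, and the classification of finite Coxeter groups allows only polynomial growth.

Section~\ref{s:history} reviews earlier work, and Section~\ref{s:prelim} collects facts about chambers, diagrams and nerves. Section~\ref{s:key} establishes the growth estimate and relates the nerve to the limit set. Theorems~\ref{th:main} and~\ref{th:vcd} are proved in Section~\ref{s:main}, and right-angled groups are treated in Section~\ref{s:right}. Section~\ref{s:further} lists open questions.

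\section{Dimension bounds}\label{s:history}

Earlier work on the dimension of Coxeter groups falls under three headings: lattices, abstract groups, and realizations of infinite covolume.

For lattices, the classical results are the following.

\begin{theorem}[\cite{Vin84,Pro,Kho}]
There is no cocompact reflection group in $\Hn$ for $n\ge30$, and none of finite covolume for $n\ge996$.
\end{theorem}

There are cocompact examples in $\mathbb{H}^8$ \cite{Bug} and examples of finite covolume in $\mathbb{H}^{21}$ \cite{Bor}. Recent work on the upper bounds is due to Guo and Zheng \cite{GZ} and to Kolpakov \cite{Kol2}; we make no claim to improve on it for lattices. Right-angled lattices exist for $n\le8$ \cite{PV}. Potyagailo and Vinberg \cite{PV} and Dufour \cite{Duf} bounded their dimension by $14$ and $12$, and the sharp bound is due to Kolpakov \cite{Kol1}. Theorem~\ref{th:right}(1) extends that bound to infinite covolume. The classical proofs use estimates for the average number of sides of a two-dimensional face. These come from the Dehn--Sommerville relations, and so depend on the boundary of the chamber being a sphere.

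For abstract groups, Januszkiewicz and \'Swi\k{a}tkowski \cite{JS} carried Vinberg's argument over to word-hyperbolic Coxeter groups that satisfy virtual Poincar\'e duality. They obtained the bound $61$, and $4$ in the right-angled case. This is the closest earlier result to ours. Their examples show that the duality hypothesis cannot be dropped from it. Without duality there are bounds that grow with the number of generators; see \cite{DHS,CKV}.

As for realizations, Felikson and Tumarkin \cite{FT} found word-hyperbolic Coxeter groups that are not hyperbolic reflection groups. In their examples all products of two generators have finite order, so the Gram matrix is prescribed and its signature can be computed. In the right-angled case every nonzero off-diagonal entry is a free parameter, and this freedom has produced reflection groups with interesting limit sets \cite{DLMR,Dou}. Every word-hyperbolic right-angled Coxeter group is a convex cocompact reflection group in some pseudo-Riemannian space $\mathbb{H}^{p,q}$ \cite{DGK}. We refer to \cite{Kap} for Kleinian groups in higher dimensions. We know of no previous bound on $\dim\Lambda(W)$ that is independent of $n$ and allows infinite covolume.

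Several of our tools are borrowed. Choosing the facet farthest from a point goes back to Nikulin's work on arithmetic reflection groups \cite{Nik}; see also Bogachev \cite{Bog}. The facts about indefinite subdiagrams in Lemma~\ref{lem:diagrams} underlie \cite{Vin84,Pro}. Bounding the cohomology of a complex through links and deletions is standard in the study of Leray numbers and regularity \cite{Weg,DHS}. The filtration in Proposition~\ref{p:limit} is a compactified form of the one used by Davis \cite[Chapter 8]{Dav}.

\section{Preliminaries}\label{s:prelim}

Throughout, $W$ is a hyperbolic reflection group in $\Hn$. Cohomology is \v{C}ech cohomology with integer coefficients. The empty complex has $\rH^{-1}=\Z$. We abbreviate $J\cup\{v\}$ and $V\setminus\{v\}$ to $J+v$ and $V-v$.

\subsection{Chambers}

We regard $\Hn$ as the upper sheet of the hyperboloid $\form{x,x}=-1$ in $\mathbb{R}^{n,1}$. Its compactification $\cH$ is the closed Klein ball, whose points are the rays of the closed future cone. The mirrors of $W$ are locally finite and cut $\Hn$ into chambers. Fix a chamber
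\[
P=\{x\in\Hn : \form{x,e_i}\le0\text{ for all }i\in S\},
\]
where the $e_i$ are the outward unit normals to the facets. The set $S$ is finite, and the reflections $r_i$ in the mirrors $H_i=e_i^\perp$ are Coxeter generators of $W$. The Gram matrix $G_{ij}=\form{e_i,e_j}$ has $G_{ij}=-\cos(\pi/m_{ij})$ if $r_ir_j$ has finite order $m_{ij}$, and $G_{ij}\le-1$ otherwise. See \cite{Vin85}.

For $p\in\Hn$ the number $|\form{p,e_i}|$ is the hyperbolic sine of the distance from $p$ to $H_i$. The next lemma says that mirrors which span a timelike vector cannot all pass close to one point.

\begin{lemma}\label{lem:test}
Let $p\in\Hn$, let $T\subseteq S$ be nonempty, and let $x=\sum_{i\in T}c_ie_i$ with all $c_i>0$. Then
\[
\max_{i\in T}\form{p,e_i}^2\ \ge\ \frac{-\form{x,x}}{(\sum_i c_i)^2}.
\]
\end{lemma}

\begin{proof}
The form is positive definite on $p^\perp$, so $\form{x,x}\ge-\form{x,p}^2$. Also $|\form{x,p}|\le(\sum c_i)\max_i|\form{p,e_i}|$.
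\end{proof}

\subsection{Diagrams}

The elements of $S$ are called \emph{nodes}. Two distinct nodes are \emph{neighbors} if $G_{ij}\neq0$, in which case $G_{ij}\le-1/2$. This makes each subset $J\subseteq S$ into a graph, and we speak of components of $J$ and distances in $J$ accordingly. Let $G_J$ be the corresponding principal submatrix. We call $J$ \emph{elliptic} if $G_J$ is positive definite, \emph{semidefinite} if $G_J$ is positive semidefinite, and \emph{indefinite} if it is not semidefinite. The subgroup $W_J$ generated by the $r_j$ with $j\in J$ is finite exactly when $J$ is elliptic. The components of a semidefinite set are diagrams of finite or affine Coxeter groups.

\begin{lemma}\label{lem:diagrams}
\begin{enumerate}[(1)]
\item If $M$ and $M'$ are indefinite, then some node of $M$ is equal to, or a neighbor of, some node of $M'$.
\item A minimal indefinite set is connected, has at most $10$ nodes, and has diameter at most $8$.
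\item If $Y$ is a nonempty connected subset of a semidefinite set $J$, then at most $20$ nodes of $J\setminus Y$ lie within distance $9$ of $Y$ in $J$.
\item If $J$ is connected and elliptic with Coxeter number $h$, the least eigenvalue of $G_J$ is $1-\cos(\pi/h)$. If $|J|\neq2$, then $h\le\max\{2|J|,30\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise the spans of $M$ and $M'$ would contain two orthogonal timelike vectors.

(2) Connectedness is clear. If a minimal indefinite set has at least three nodes, its Gram entries are at least $-1$, and it is the diagram of a hyperbolic Coxeter simplex of finite volume. These diagrams are classified \cite[\S\S6.8--6.9]{Hum}. They have at most ten nodes, and none of the three with ten nodes is a path.

(3) By the classification of finite and affine diagrams, each component of $J$ is either a cycle, or a tree consisting of a path and at most two further nodes. At most $18$ nodes of the cycle or path lie outside $Y$ and within distance $9$ of it.

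(4) See \cite[\S1.4]{GHJ} for the eigenvalue and \cite[\S3.18]{Hum} for the Coxeter numbers.
\end{proof}

\subsection{Perpendiculars}

Fix a point $o$ in the interior of $P$ and put $s_i=-\form{o,e_i}>0$. For an elliptic set $J$, let $s_J$ be the column vector $(s_j)_{j\in J}$, and define
\[
Q(J)=s_J^{\mathsf T}G_J^{-1}s_J,\qquad
o_J=o+\sum_{j\in J}(G_J^{-1}s_J)_j\,e_j,\qquad
p_J=\frac{o_J}{\sqrt{1+Q(J)}}.
\]
Here $Q(\varnothing)=0$. The vector $o_J$ is the component of $o$ orthogonal to the span of $J$, and $Q(J)$ is the squared norm of the other component. Thus $p_J$ is the foot of the perpendicular from $o$ to $\bigcap_{j\in J}H_j$, and $Q(J)=\sinh^2d(o,p_J)$. Note that $Q(J)$ is the sum of the values of $Q$ on the components of $J$, and that $Q(\{v\})=s_v^2$.

\begin{lemma}\label{lem:foot}
Let $J$ be elliptic. Then $p_J\in P$. If $v\notin J$ and $J+v$ is elliptic, then
\[
Q(J+v)-Q(J)\ \ge\ (1+Q(J))\,\form{p_J,e_v}^2 .
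\]
\end{lemma}

\begin{proof}
A positive definite matrix with nonpositive off-diagonal entries has an inverse with nonnegative entries. Hence $\form{o_J,e_i}\le-s_i$ for $i\notin J$, and $p_J\in P$. Let $f$ be the component of $e_v$ orthogonal to the span of $J$. Then $0<\form{f,f}\le1$ and $\form{o,f}=\form{o_J,e_v}$. Therefore
\[
Q(J+v)-Q(J)=\frac{\form{o,f}^2}{\form{f,f}}\ge\form{o_J,e_v}^2.\qedhere
\]
\end{proof}

Write $\overline P$ and $\overline H_i$ for closures in $\cH$. If the $\overline H_j$ with $j\in J$ have a common point, then $J$ is semidefinite, because the orthogonal complement of a timelike or lightlike vector is positive semidefinite.

\begin{lemma}\label{lem:cusp}
Let $J$ be semidefinite but not elliptic. Then $\bigcap_{j\in J}\overline H_j$ is a single point $\xi_J$, which lies in $\overline P\cap\partial\Hn$. For $T\subseteq S$, the set $J\cup T$ is semidefinite if and only if $\xi_J\in\overline H_i$ for all $i\in T$.
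\end{lemma}

\begin{proof}
By the Perron--Frobenius theorem, $G_J$ has a nonzero kernel vector $c$ with nonnegative entries. The vector $\delta=\sum c_je_j$ is orthogonal to each $e_j$ with $j\in J$, so $\form{\delta,\delta}=0$. Moreover $\form{\delta,o}<0$, and $\form{\delta,e_i}\le0$ for all $i\in S$. So $\delta$ represents a point $\xi_J$ of $\overline P\cap\partial\Hn$. No other point of $\cH$ is orthogonal to $\delta$. Finally, if $J\cup T$ is semidefinite, then the null vector $\delta$ is orthogonal to the whole span of $J\cup T$. The converse was noted above.
\end{proof}

\subsection{Nerves}

Let $L$ be the simplicial complex of elliptic subsets of $S$, which is the usual nerve of $W$. Let $K\supseteq L$ be the complex of semidefinite subsets. For $I\subseteq S$ we write $L_I$ and $K_I$ for the full subcomplexes on $I$. By Lemmas~\ref{lem:foot} and~\ref{lem:cusp}, $K$ is the nerve of the family of compact convex sets
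\[
F_i=\overline P\cap\overline H_i\qquad(i\in S).
\]
So $K_I$ is homotopy equivalent to $\bigcup_{i\in I}F_i$.

\begin{lemma}\label{lem:compare}
Let $r$ be the largest rank of a free abelian subgroup of $W$. Then $H^k(K_I,L_I)=0$ for all $I\subseteq S$ and all $k>r$.
\end{lemma}

\begin{proof}
Sort the simplices $J$ of $K_I$ that are not in $L_I$ according to the point $\xi_J$. Those with $\xi_J=\xi$ are the non-elliptic subsets of $I(\xi)=\{i\in I:\xi\in\overline H_i\}$. Hence $H^k(K_I,L_I)$ is the direct sum of the groups $H^k(K_{I(\xi)},L_{I(\xi)})$. The complex $K_{I(\xi)}$ is a simplex. The complex $L_{I(\xi)}$ is a join, with one factor for each component of $I(\xi)$. An elliptic component contributes a simplex. An affine component with $t+1$ nodes contributes a $(t-1)$-sphere, and its group contains $\Z^t$. So $L_{I(\xi)}$ is contractible or is a sphere of dimension at most $r-1$.
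\end{proof}

We will also use Davis's formula \cite[Corollary 8.5.5]{Dav}:
\begin{equation}\label{eq:davis}
\vcd W=\max\{k+1:\ \rH^k(L_{S\setminus T})\neq0\text{ for some elliptic }T\}.
\end{equation}

\section{Key ingredients of the proof}\label{s:key}

\subsection{Links and deletions}

\begin{definition}
Let $J$ and $V$ be disjoint subsets of $S$, with $J$ semidefinite, and consider the simplicial complex
\[
K(J,V)=\{T\subseteq V:\ J\cup T\text{ is semidefinite}\}.
\]
For $d\ge-1$, we call $(J,V)$ a \emph{pair of degree $d$} if $\rH^d(K(J,V))\neq0$. Such a pair is \emph{minimal} if $(J,V')$ is not a pair of degree $d$ for any proper subset $V'$ of $V$.
\end{definition}

In particular $K(\varnothing,I)=K_I$.

\begin{lemma}\label{lem:pair}
Let $(J,V)$ be a pair of degree $d\ge0$.
\begin{enumerate}[(1)]
\item The set $J$ is elliptic and the set $J\cup V$ is indefinite.
\item For each $v\in V$, either $(J,V-v)$ is a pair of degree $d$, or $(J+v,V-v)$ is a pair of degree $d-1$.
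\item If $(J,V)$ is minimal and $d\ge1$, then for each $v\in V$ the set $J+v$ is elliptic and $(J+v,V-v)$ is a pair of degree $d-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $J\cup V$ is semidefinite, then $K(J,V)$ is a simplex, possibly empty. The same holds if $J$ is not elliptic, by Lemma~\ref{lem:cusp}. A simplex has no reduced cohomology in degree $d\ge0$.

(2) If $J+v$ is indefinite, then $K(J,V)=K(J,V-v)$. Otherwise $v$ is a vertex of $K(J,V)$ with link $K(J+v,V-v)$, and there is an exact sequence
\[
\rH^{d-1}(K(J+v,V-v))\longrightarrow\rH^d(K(J,V))\longrightarrow\rH^d(K(J,V-v)).
\]

(3) This follows from (2) and (1).
\end{proof}

\subsection{Nodes with many neighbors}

Here we show that a pair of large degree contains a node with ten neighbors. The base point plays no role in this subsection.

\begin{lemma}\label{lem:near}
Let $M\subseteq S$ be indefinite and let $(J,V)$ be a pair of degree $d\ge0$. Then there are $m\in M$ and $v\in V$ whose distance in $J\cup\{m,v\}$ is at most $9$.
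\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pair}(1), there is a minimal indefinite set $M'\subseteq J\cup V$, and it meets $V$. By Lemma~\ref{lem:diagrams}(1), some $m\in M$ is equal to or a neighbor of some $m'\in M'$. Take a shortest path in $M'$ from $m'$ to $V$, and call its last node $v$. The path has at most eight edges by Lemma~\ref{lem:diagrams}(2), and its other nodes lie in $J$.
\end{proof}

A \emph{move toward $M$} consists of choosing $v$ as in Lemma~\ref{lem:near} and replacing $(J,V)$ by a pair supplied by Lemma~\ref{lem:pair}(2). The move either discards $v$ and keeps the degree, or \emph{adds} $v$ to $J$ and lowers the degree by one. A move is available whenever the degree is nonnegative. Each move shrinks $V$, so every sequence of moves is finite.

\begin{proposition}\label{p:ten}
If $(J,V)$ is a pair of degree $d\ge400$, then some node of $J\cup V$ has at least ten neighbors in $J\cup V$.
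\end{proposition}

\begin{proof}
Put $U=J\cup V$, and suppose that each node of $U$ has at most nine neighbors in $U$. Choose a minimal indefinite set $M\subseteq U$.

\emph{Stage 1.} Starting from $(J,V)$, make moves toward $M$ as long as the current pair $(J',V')$ has nonnegative degree and satisfies
\begin{equation}\label{eq:alive}
J'+m\text{ is semidefinite for every }m\in M.
\end{equation}
Each node added so far lies, for some $m\in M$, within distance $9$ of $m$ in $J'+m$. While \eqref{eq:alive} holds, Lemma~\ref{lem:diagrams} allows at most $21|M|\le210$ such nodes. Counting the last move, this stage adds at most $211$ nodes. It therefore ends at a pair $(J_1,V_1)$ of degree at least $189$, and it ends because \eqref{eq:alive} fails. Fix $m\in M$ such that $J_1+m$ is indefinite.

\emph{Stage 2.} Choose a minimal indefinite set $M_1\subseteq J_1+m$. It contains $m$. Starting from $(J_1,V_1)$, make moves toward $M_1$ until we reach a pair $(J_2,V_2)$ of degree $-1$. Then
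\[
|J_2\setminus J_1|\ge190 .
\]
Since $J_2$ is semidefinite and contains $J_1$, it does not contain $m$. Let $N$ be the set of neighbors of $m$ in $J_2$, so that $|N|\le9$. Put
\[
Y=(M_1-m)\cup N\subseteq J_2 .
\]
As $M_1$ is connected, each component of $Y$ meets $N$. So $Y$ has at most nine components.

Each node added in this stage lies, for some $m_1\in M_1$, within distance $9$ of $m_1$ in $J_2+m_1$. If $m_1=m$, a shortest path from $m_1$ to that node enters $N$ at its first step and then stays in $J_2$. If $m_1\neq m$, then $m_1\in Y$. In both cases the node lies within distance $9$ of $Y$ in $J_2$. By Lemma~\ref{lem:diagrams}(3), at most $9\cdot20$ of the added nodes are outside $Y$. Those inside $Y$ belong to $N$, since $M_1-m\subseteq J_1$. Hence $|J_2\setminus J_1|\le189$, a contradiction.
\end{proof}

\subsection{Farthest mirrors}

A node with many neighbors forces one of the corresponding mirrors to be far from $p_J$.

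\begin{corollary}\label{cor:growth}
If $(J,V)$ is a minimal pair of degree $d\ge400$, then some $v\in V$ satisfies
\[
Q(J+v)-Q(J)\ \ge\ \tfrac1{14}\,(1+Q(J)).
\]
\end{corollary}

\begin{proof}
By Proposition~\ref{p:ten} there is a node $z$ with distinct neighbors $i_1,\dots,i_{10}$, all eleven nodes lying in $J\cup V$. The vector $x=4e_z+e_{i_1}+\dots+e_{i_{10}}$ has
\[
\form{x,x}\le16+10-40=-14,
\]
and its coefficients add up to $14$. By Lemma~\ref{lem:test}, one of these eleven nodes $v$ has $\form{p_J,e_v}^2\ge1/14$. The mirrors indexed by $J$ contain $p_J$, so $v\in V$. The set $J+v$ is elliptic by Lemma~\ref{lem:pair}(3), and Lemma~\ref{lem:foot} applies.
\end{proof}

\begin{definition}\label{defn:sequence}
Suppose $\rH^k(K_I)\neq0$ with $k\ge1$. Put $J_0=\varnothing$ and choose $V_0\subseteq I$ so that $(J_0,V_0)$ is a minimal pair of degree $k$. For $j=1,\dots,k$, choose $v_j\in V_{j-1}$ so that $Q(J_{j-1}+v_j)$ is as large as possible. Put $J_j=J_{j-1}+v_j$, and choose $V_j\subseteq V_{j-1}-v_j$ so that $(J_j,V_j)$ is a minimal pair of degree $k-j$. We call the result a \emph{farthest sequence}.
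\end{definition}

Lemma~\ref{lem:pair}(3) guarantees that these choices can be made and that each $J_j$ is elliptic. The first choice gives
\begin{equation}\label{eq:first}
s_v\le s_{v_1}\quad\text{for all }v\in V_0 .
\end{equation}

\subsection{From the nerve to the limit set}

For convex cocompact groups the next statement follows from \eqref{eq:davis} and \cite{BM}. We give a direct proof that allows cusps.

\begin{proposition}\label{p:limit}
Let $d\ge0$, and suppose $\rH^k(K_I)=0$ for all $I\subseteq S$ and all $k>d$. Then $\dim\Lambda(W)\le d$.
\end{proposition}

\begin{proof}
We may assume that $W$ is infinite. Write $\Lambda=\Lambda(W)$. For $x\in\overline P$ put $S_x=\{i\in S:x\in\overline H_i\}$. Near $x$, the set $\overline P$ agrees with the closure of a chamber of $W_{S_x}$. Consequently:
\begin{equation}\label{eq:nbhd}
\text{if $S_x$ is elliptic, then $W_{S_x}\overline P$ is a neighborhood of $x$ in $\cH$.}
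\end{equation}
Such a point $x$ is not in $\Lambda$. By Lemma~\ref{lem:cusp}, the set $\overline P\cap\Lambda$ is finite.

Only finitely many mirrors meet a given compact set. So in the Poincar\'e ball centered at $o$, the Euclidean diameters of the mirrors tend to zero. We use this twice below.

\emph{Claim 1.} $H^k(\Lambda)=0$ for $k>d$.

List the elements $w_1,w_2,\dots$ of $W$ in order of nondecreasing word length $\ell$. Let $X_t$ be the closure in $\cH$ of $\bigcup_{j>t}w_jP$. Then $X_0=\cH$ and $X_{t-1}=X_t\cup w_t\overline P$.

Clearly $\Lambda\subseteq\bigcap_tX_t$. Conversely, let $\xi\in\bigcap_tX_t$. Every convex neighborhood of $\xi$ meets infinitely many chambers, and hence infinitely many mirrors. So a sequence of distinct mirrors converges to $\xi$, and so do the reflections of $o$ in these mirrors. Thus $\bigcap_tX_t=\Lambda$.

Fix $t$, put $w=w_t$, and let $I=\{i\in S:\ell(wr_i)>\ell(w)\}$. The set $S\setminus I$ is elliptic, and $w$ is the unique longest element of $wW_{S\setminus I}$ \cite[\S4.7]{Dav}. We assert that
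\[
X_t\cap w\overline P=w\bigcup_{i\in I}F_i .
\]
If $i\in I$, then $wF_i\subseteq wr_i\overline P\subseteq X_t$. If $x\in\overline P$ lies in no $F_i$ with $i\in I$, then $S_x\subseteq S\setminus I$. By \eqref{eq:nbhd}, a neighborhood of $wx$ is then covered by $w_1\overline P,\dots,w_t\overline P$, so $wx\notin X_t$. This proves the assertion.

Since $\overline P$ is contractible, excision gives
\[
H^{k+1}(X_{t-1},X_t)\cong H^{k+1}\Bigl(\overline P,\bigcup_{i\in I}F_i\Bigr)\cong\rH^k(K_I)=0\qquad(k>d).
\]
So $H^k(X_{t-1})\to H^k(X_t)$ is onto, and by induction $H^k(X_t)=0$ for all $t$. The continuity of \v{C}ech cohomology proves Claim 1.

Each mirror of $W$ bounds an open round disc in $\partial\Hn$ on the side away from $o$. Call the intersection of such a disc with $\Lambda$ a \emph{cap}.

\emph{Claim 2.} Every cap $B$ has $H^k_c(B)=0$ for $k>d$.

Define a map on $\Lambda$ by applying the reflection in the mirror to the points of $B$ and fixing all other points. This is a retraction of $\Lambda$ onto $\Lambda\setminus B$. Hence $H^k_c(B)=H^k(\Lambda,\Lambda\setminus B)$ injects into $H^k(\Lambda)$, and Claim 1 applies.

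\emph{Claim 3.} All but countably many points of $\Lambda$ have a neighborhood basis consisting of caps.

Let $\xi\in\Lambda$. If the ray from $o$ to $\xi$ crosses infinitely many mirrors, the corresponding caps contain $\xi$ and their diameters tend to zero. Otherwise the ray ends in a single chamber, so $\xi$ lies in the countable set $W(\overline P\cap\Lambda)$.

Now suppose $k=\dim\Lambda>d$. By Alexandroff's theorem \cite[Chapter VIII]{HW}, some open set $U\subseteq\Lambda$ has $H^k_c(U)\neq0$, whereas $H_c^{k+1}$ vanishes on all open subsets of $\Lambda$. By the Mayer--Vietoris sequence and Claim 2, $H^k_c$ vanishes on finite unions of caps. Passing to the direct limit, it vanishes on arbitrary unions of caps. Let $U'$ be the union of the caps contained in $U$. By Claim 3 the closed subset $U\setminus U'$ of $U$ is countable, so it has dimension at most zero. Since $k\ge1$, both outer terms of the exact sequence
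\[
H_c^k(U')\longrightarrow H_c^k(U)\longrightarrow H_c^k(U\setminus U')
\]
vanish. This contradicts the choice of $U$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}\label{s:main}

Theorems~\ref{th:main} and~\ref{th:vcd} both come from the following statement about the nerve.

\begin{theorem}\label{th:nerve}
For every hyperbolic reflection group, $\rH^k(K_I)=0$ for all $I\subseteq S$ and all $k\ge700$.
\end{theorem}

\begin{proof}
Suppose $\rH^k(K_I)\neq0$ with $k\ge700$, and take a farthest sequence. Put $s=s_{v_1}$ and $\Delta_j=Q(J_j)-Q(J_{j-1})$. Then $Q(J_1)=s^2$. For $j\le300$ the pair $(J_{j-1},V_{j-1})$ has degree greater than $400$. So Corollary~\ref{cor:growth} and the choice of $v_j$ give
\begin{equation}\label{eq:growth}
\Delta_j\ge\tfrac1{14}\,Q(J_{j-1}),\qquad Q(J_j)\ge\bigl(\tfrac{15}{14}\bigr)^{j-1}s^2\qquad(2\le j\le300).
\end{equation}

The dihedral components of $J_{300}$ may have large Coxeter numbers, so we first remove them. Suppose that $\{v_a,v_b\}$ is a component of $J_{300}$, with $a<b$. Then $v_a$ has no neighbor in $J_{a-1}$, so $\Delta_a=s_{v_a}^2\le s^2$ by \eqref{eq:first}. If $a\ge2$, then \eqref{eq:growth} gives $(15/14)^{a-2}\le14$. Since $(15/14)^{39}>14$, we have $a\le40$. So there are at most $40$ components with two nodes. Delete the later node $v_b$ from each of them, and call the remaining set $J^*$.

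Put $J^*_j=J^*\cap J_j$. If $v_j\in J^*$, then the component of $v_j$ in $J_j$ contains no deleted node. As $Q$ is additive over components, for such $j\ge2$ we have
\[
Q(J^*_j)-Q(J^*_{j-1})=\Delta_j\ge\tfrac1{14}\,Q(J_{j-1})\ge\tfrac1{14}\,Q(J^*_{j-1}).
\]
The node $v_1$ belongs to $J^*$, and so do at least $259$ of the nodes $v_2,\dots,v_{300}$. Therefore
\begin{equation}\label{eq:lower}
Q(J^*)\ge\bigl(\tfrac{15}{14}\bigr)^{259}s^2>5\cdot10^7\,s^2 .
\end{equation}

On the other hand, $J^*$ is elliptic, has at most $300$ nodes, and has no component with exactly two nodes. By Lemma~\ref{lem:diagrams}(4), the least eigenvalue of $G_{J^*}$ is at least $1-\cos(\pi/600)$, which exceeds $300^{-2}$. Using \eqref{eq:first}, we get
\[
Q(J^*)\le300^2\sum_{v\in J^*}s_v^2\le300^3s^2=2.7\cdot10^7\,s^2 .
\]
This contradicts \eqref{eq:lower}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
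Combine Theorem~\ref{th:nerve} with Proposition~\ref{p:limit}, taking $d=699$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:vcd}]
Let $k\ge\max\{700,r\}$. In the exact sequence
\[
\rH^k(K_I)\longrightarrow\rH^k(L_I)\longrightarrow H^{k+1}(K_I,L_I)
\]
the outer terms vanish, by Theorem~\ref{th:nerve} and Lemma~\ref{lem:compare}. Now apply \eqref{eq:davis}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:qi}]
Suppose a word-hyperbolic group is quasi-isometric to a hyperbolic reflection group $W$. Then $W$ is word-hyperbolic, and the two groups have homeomorphic boundaries. As $W$ does not contain $\Z^2$, Theorem~\ref{th:vcd} gives $\vcd W\le700$. By Bestvina and Mess \cite{BM}, $\dim\partial W=\vcd W-1<700$.
\end{proof}

\section{Right-angled groups}\label{s:right}

In this section $W$ is right-angled. Thus neighbors satisfy $G_{ij}\le-1$, and a set is elliptic exactly when no two of its nodes are neighbors. The nerve $L$ is a flag complex, whose edges join the nodes that are \emph{not} neighbors.

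\subsection{The dimension bounds}

Farthest sequences are now easy to control.

\begin{lemma}\label{lem:right}
Take a farthest sequence for $\rH^k(K_I)\neq0$, and let $1\le j\le k-1$. Then $\rH^{k-j}(K_{V_j})\neq0$, and
\[
\form{p_{J_j},e_v}^2<1/j\quad\text{for all }v\in V_j .
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:pair}(3), no node of $V_j$ has a neighbor in $J_j$. So $K(J_j,V_j)=K_{V_j}$, which gives the first statement. For elliptic $J$ we have $Q(J)=\sum_{i\in J}s_i^2$. Hence each $v_i$ maximizes $s_v$ over $V_{i-1}$, and $s_v\le s_{v_i}$ for all $v\in V_j$ and $i\le j$. It follows that
\[
\form{p_{J_j},e_v}^2=\frac{s_v^2}{1+s_{v_1}^2+\dots+s_{v_j}^2}<\frac1j.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:right}(1)]
Suppose $\rH^k(K_I)\neq0$ with $k\ge2$. Apply Lemma~\ref{lem:right} with $j=k-1$ and put $V=V_j$. Then $\rH^1(K_V)\neq0$.

We claim that some $z\in V$ has two neighbors $a,b\in V$. If not, each component of $V$ has at most two nodes. By Lemma~\ref{lem:diagrams}(1), at most one component is indefinite. So $K_V$ is a simplex, or the join of two points with a possibly empty simplex. In either case $\rH^1(K_V)=0$, and the claim follows.

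The vector $x=3e_z+2e_a+2e_b$ has $\form{x,x}\le9+4+4-24=-7$, and its coefficients add up to $7$. Lemmas~\ref{lem:test} and~\ref{lem:right} give $1/7<1/(k-1)$, that is, $k\le7$. By Proposition~\ref{p:limit}, $\dim\Lambda(W)\le7$. Equality holds for the right-angled polytope of finite volume in $\mathbb{H}^8$ described in \cite{PV}.
\end{proof}

Recall that a flag complex is \emph{no-square} if it has no induced cycle of length four.

\begin{lemma}\label{lem:triple}
A finite flag no-square complex $Z$ with $\rH^2(Z)\neq0$ has three pairwise non-adjacent vertices.
\end{lemma}

\begin{proof}
Passing to a full subcomplex, we may assume that deleting any vertex kills $\rH^2$. Choose a vertex $v$. As in Lemma~\ref{lem:pair}, its link has $\rH^1\neq0$. The flag complex of a chordal graph has contractible components, so the link contains an induced cycle $C$ of length at least four, and hence at least five. If the length is at least six, then $C$ already contains the required vertices.

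Suppose $C$ is a pentagon. Since $Z$ is not a cone, some vertex $w\neq v$ is not adjacent to $v$. Any two vertices of $C$ adjacent to $w$ are adjacent to each other, for otherwise they would form an induced square with $v$ and $w$. So three consecutive vertices of $C$ are not adjacent to $w$. The two outer ones, together with $w$, are pairwise non-adjacent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:right}(2)]
Since $W$ does not contain $\Z^2$, the complex $L$ is no-square. By Lemma~\ref{lem:compare}, $\rH^k(K_I)\cong\rH^k(L_I)$ for all $I$ and all $k\ge2$. Suppose this group is nonzero for some $k\ge3$. Apply Lemma~\ref{lem:right} with $j=k-2$ and put $V=V_j$. Then $\rH^2(L_V)\neq0$. By Lemma~\ref{lem:triple}, there are $a,b,c\in V$ that are pairwise non-adjacent in $L$, and so are pairwise neighbors. The vector $x=e_a+e_b+e_c$ has $\form{x,x}\le3-6=-3$. Lemmas~\ref{lem:test} and~\ref{lem:right} give $1/3<1/(k-2)$, that is, $k\le4$. The two bounds now follow from Proposition~\ref{p:limit} and \eqref{eq:davis}.
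\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
We may assume $m\ge2$. Then $\Lambda(W)$ contains the sphere $\partial\mathbb{H}^m$, of dimension $m-1$. Apply Theorems~\ref{th:main} and~\ref{th:right}(1).
\end{proof}

\subsection{A two-dimensional example}

Large dimension is not the only obstruction to being a hyperbolic reflection group. The Hoffman--Singleton graph \cite{HS} is $7$-regular, has $50$ vertices and has girth five. Its adjacency matrix $A$ has eigenvalue $7$ on the all-ones vector $\one$, and eigenvalues $2$ and $-3$ on $\one^\perp$. The right-angled Coxeter group with this graph as its nerve is word-hyperbolic and has $\vcd$ two.

\begin{proposition}\label{p:HS}
The right-angled Coxeter group whose nerve is the Hoffman--Singleton graph is not isomorphic to any hyperbolic reflection group.
\end{proposition}

\begin{proof}
Suppose it is isomorphic to $W$. The finite subgroups of $W$ then have exponent at most two, so $W$ is right-angled. A right-angled Coxeter group determines its nerve \cite{Rad}. We therefore obtain unit vectors $e_v\in\mathbb{R}^{n,1}$, indexed by the vertices of the graph, with $G_{uv}=0$ on edges and $G_{uv}\le-1$ on non-edges.

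The vector $y=\sum_ve_v$ is timelike. Write $\form{y,y}=-2500\mu$. In this proof we take $o=y/(50\sqrt\mu)$ and $s_v=-\form{o,e_v}$. The mean of the $s_v$ is $\sqrt\mu$, so $s=\sqrt\mu\,\one+t$ with $t\perp\one$.

Fix $v$, and let $y_v$ be the sum of the $e_u$ over the seven vertices $u$ adjacent to $v$. These vertices are pairwise non-adjacent, so $\form{y_v,y_v}\le-35$. Also $y_v\perp e_v$. Pairing $y_v$ with the unit timelike vector $(o+s_ve_v)/\sqrt{1+s_v^2}$ gives $(As)_v^2\ge35(1+s_v^2)$. Summing over $v$,
\[
2450\mu+9|t|^2\ \ge\ |As|^2\ \ge\ 1750+35\,(50\mu+|t|^2).
\]
Hence $26|t|^2\le700\mu-1750$. In particular $\mu\ge5/2$ and $|t|^2\le27\mu$.

The matrix $G+ss^{\mathsf T}$ is positive semidefinite, being the Gram matrix of the projections of the $e_v$ to $o^\perp$. The matrix $X=2\,\mathrm{Id}-A+\frac1{10}\one\one^{\mathsf T}$ annihilates $\one$, and its eigenvalues are $0$ and $5$. Since $\operatorname{tr}(AG)=0$, we obtain
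\[
0\le\operatorname{tr}\bigl(X(G+ss^{\mathsf T})\bigr)=100-250\mu+t^{\mathsf T}Xt\le100-115\mu .
\]
This contradicts $\mu\ge5/2$.
\end{proof}

\section{Further questions}\label{s:further}

\subsection{Optimal constants}

The constant $700$ is surely far from the truth. The lattices of Borcherds \cite{Bor} and Bugaenko \cite{Bug} have limit sets of dimension $20$ and $7$, and we know of no group of infinite covolume that does better.

\begin{question}
Is the largest value of $\dim\Lambda(W)$ attained by a lattice? Among convex cocompact reflection groups, is it attained by a cocompact one?
\end{question}

For right-angled groups, Theorem~\ref{th:right}(1) answers the first question affirmatively. The second comes down to one case.

\begin{question}
Is there a word-hyperbolic right-angled hyperbolic reflection group with $\vcd$ five?
\end{question}

\subsection{Other actions}

Our argument uses that the generators act as reflections. It does not exclude other discrete actions of the same abstract groups.

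\begin{question}
Does every word-hyperbolic Coxeter group admit a convex cocompact action on some real hyperbolic space?
\end{question}

Finally, the groups of \cite{JS} do act by reflections on spaces $\mathbb{H}^{p,q}$ \cite{DGK}, where the Gram matrix may have several negative eigenvalues.

\begin{question}
How many negative eigenvalues must a Gram matrix of a word-hyperbolic Coxeter group have, as a function of the $\vcd$ of the group?
\end{question}

\begin{thebibliography}{DLMR}

\bibitem[ALR]{ALR} I.~Agol, D.~D.~Long and A.~W.~Reid, \emph{The Bianchi groups are separable on geometrically finite subgroups}, Ann. of Math. 153 (2001), 599--621.

\bibitem[BHW]{BHW} N.~Bergeron, F.~Haglund and D.~T.~Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. Lond. Math. Soc. 83 (2011), 431--448.

\bibitem[BM]{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991), 469--481.

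\bibitem[Bog]{Bog} N.~V.~Bogachev, \emph{Classification of $(1,2)$-reflective anisotropic hyperbolic lattices of rank $4$}, Izv. Math. 83 (2019), 1--19.

\bibitem[Bor]{Bor} R.~E.~Borcherds, \emph{Automorphism groups of Lorentzian lattices}, J. Algebra 111 (1987), 133--153.

\bibitem[Bug]{Bug} V.~O.~Bugaenko, \emph{Arithmetic crystallographic groups generated by reflections, and reflective hyperbolic lattices}, Adv. Soviet Math. 8 (1992), 33--55.

\bibitem[CKV]{CKV} A.~Constantinescu, T.~Kahle and M.~Varbaro, \emph{Linear syzygies, hyperbolic Coxeter groups and regularity}, Compos. Math. 155 (2019), 1076--1097.

\bibitem[DGK]{DGK} J.~Danciger, F.~Gu\'eritaud and F.~Kassel, \emph{Convex cocompactness in pseudo-Riemannian hyperbolic spaces}, Geom. Dedicata 192 (2018), 87--126.

\bibitem[DHS]{DHS} H.~Dao, C.~Huneke and J.~Schweig, \emph{Bounds on the regularity and projective dimension of ideals associated to graphs}, J. Algebraic Combin. 38 (2013), 37--55.

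\bibitem[Dav]{Dav} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[Dou]{Dou} S.~Douba, \emph{Convex cocompact right-angled Gromov--Thurston polyhedra}, arXiv:2608.19640.

\bibitem[DLMR]{DLMR} S.~Douba, G.-S.~Lee, L.~Marquis and L.~Ruffoni, \emph{Convex cocompact groups in real hyperbolic spaces with limit set a Pontryagin sphere}, preprint, 2025.

\bibitem[Duf]{Duf} G.~Dufour, \emph{Notes on right-angled Coxeter polyhedra in hyperbolic spaces}, Geom. Dedicata 147 (2010), 277--282.

\bibitem[FT]{FT} A.~Felikson and P.~Tumarkin, \emph{A series of word-hyperbolic Coxeter groups}, arXiv:math/0507389.

\bibitem[GHJ]{GHJ} F.~M.~Goodman, P.~de la Harpe and V.~F.~R.~Jones, \emph{Coxeter graphs and towers of algebras}, Springer, 1989.

\bibitem[GZ]{GZ} L.~Guo and F.~Zheng, \emph{Dimension bounds for finite-volume hyperbolic Coxeter polytopes}, arXiv:2611.01795.

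\bibitem[HS]{HS} A.~J.~Hoffman and R.~R.~Singleton, \emph{On Moore graphs with diameters $2$ and $3$}, IBM J. Res. Develop. 4 (1960), 497--504.

\bibitem[Hum]{Hum} J.~E.~Humphreys, \emph{Reflection groups and Coxeter groups}, Cambridge University Press, 1990.

\bibitem[HW]{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem[JS]{JS} T.~Januszkiewicz and J.~\'Swi\k{a}tkowski, \emph{Hyperbolic Coxeter groups of large dimension}, Comment. Math. Helv. 78 (2003), 555--583.

\bibitem[Kap]{Kap} M.~Kapovich, \emph{Kleinian groups in higher dimensions}, in: Geometry and dynamics of groups and spaces, Progr. Math. 265, Birkh\"auser, 2008.

\bibitem[Kho]{Kho} A.~G.~Khovanskii, \emph{Hyperplane sections of polyhedra, toric varieties, and discrete groups in Lobachevskii space}, Funct. Anal. Appl. 20 (1986), 41--50.

\bibitem[KW]{KW} S.~Kim and G.~S.~Walsh, \emph{Coxeter groups, hyperbolic cubes, and acute triangulations}, arXiv:1306.6025.

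\bibitem[Kol1]{Kol1} A.~Kolpakov, \emph{Sharp dimension bounds for right-angled hyperbolic polytopes}, arXiv:2610.38900.

\bibitem[Kol2]{Kol2} A.~Kolpakov, \emph{Linear programming certificates for dimension bounds of hyperbolic Coxeter polytopes}, arXiv:2611.31913.

\bibitem[Nik]{Nik} V.~V.~Nikulin, \emph{On arithmetic groups generated by reflections in Lobachevskii spaces}, Math. USSR-Izv. 16 (1981), 573--601.

\bibitem[PV]{PV} L.~Potyagailo and E.~Vinberg, \emph{On right-angled reflection groups in hyperbolic spaces}, Comment. Math. Helv. 80 (2005), 63--73.

\bibitem[Pro]{Pro} M.~N.~Prokhorov, \emph{The absence of discrete reflection groups with a noncompact fundamental polyhedron of finite volume in Lobachevsky space of large dimension}, Math. USSR-Izv. 28 (1987), 401--411.

\bibitem[Rad]{Rad} D.~G.~Radcliffe, \emph{Rigidity of graph products of groups}, Algebr. Geom. Topol. 3 (2003), 1079--1088.

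\bibitem[Vin84]{Vin84} E.~B.~Vinberg, \emph{The absence of crystallographic groups of reflections in Lobachevsky spaces of large dimension}, Trudy Moskov. Mat. Obshch. 47 (1984), 68--102.

\bibitem[Vin85]{Vin85} E.~B.~Vinberg, \emph{Hyperbolic reflection groups}, Russian Math. Surveys 40 (1985), 31--75.

\bibitem[Weg]{Weg} G.~Wegner, \emph{$d$-collapsing and nerves of families of convex sets}, Arch. Math. 26 (1975), 317--321.

\end{thebibliography}

\end{document}
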